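\documentclass[onecolumn,american]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{babel}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{A Hedging Approach to Online Randomness Extraction Which Tolerates a Linear Number of Bad Players}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $\ell$ players broadcast one message each in a fixed order. The good players send uniform messages, while $b$ unknown bad players choose theirs after hearing the earlier ones. Extracting a nearly uniform output from such an online non-oblivious symbol-fixing source was known to be possible for $b$ of order $\ell/\log\ell$ with one-bit messages, and for $b$ of order $\ell/\log^{*}\ell$ with messages of $\log\ell$ bits. We show that the smallest achievable error is $\Theta(b/\ell)$, for every $b$ and every message length. In particular, a constant fraction of bad players can be tolerated even with one-bit messages. One step of the proof resembles the dynamic hedging used in Li's game-theoretic information theory. We regard the locations of the bad players as the moves of an adversary in a deterministic game, and insure each stage of the protocol against their concentration at a price that is summable over the stages. The same tools give a leader election protocol with linear resilience, one bit per player per round, and $O(\log\log\ell)$ rounds.
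\end{abstract}

\section{Introduction}

Randomness is often collected from parties who cannot all be trusted. In collective coin flipping \cite{benor}, each of $\ell$ players announces a bit, and a fixed function of the announcements is taken as the common coin. If the bad players may wait for all the good ones, then $O(\ell/\log\ell)$ of them can nearly determine the outcome \cite{kkl}. If the players speak many times, a constant fraction of bad players can be tolerated \cite{alonnaor,rz,feige}.

Between these two settings lies a natural third one. Each player speaks once, in an order fixed in advance, and a bad player hears only the earlier players. The resulting sequence is called an online non-oblivious symbol-fixing (oNOSF) source, or a bit-fixing (oNOBF) source when the messages are single bits \cite{aorsv,cgr,cgrs}. Chattopadhyay, Gurumukhani, Ringach and Servedio \cite{cgrs} constructed extractors that tolerate $\Omega(\ell/\log\ell)$ bad players with one-bit messages, and $\Omega(\ell/\log^{*}\ell)$ with messages of $\log\ell$ bits. The known attacks need a constant fraction of the players to cause a constant error. The threshold was left open:

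\smallskip
\emph{How many bad players can be tolerated when everyone speaks once in a fixed order? Must their fraction tend to zero?}
\smallskip

We prove that the threshold is linear in $\ell$, whatever the message length. More precisely, the smallest achievable error against $b$ bad players is $\Theta(b/\ell)$ (Theorem \ref{thm:main}).

The difficulty is that the known protocols work in stages, and that in a fixed order each stage needs its own interval of time. If there are $g$ stages, then $\ell/g$ bad players can occupy one of them entirely. This would not happen if the bad players were placed at random, but no such assumption is available. Our treatment resembles the way that Li \cite{li}, following Ville \cite{ville} and Shafer and Vovk \cite{shafer}, removes probability from channel coding. The adversary is allowed to behave arbitrarily, and we buy insurance against the behaviors that a random adversary would avoid. Here the insured event is that the bad players are unevenly spread over an interval. One premium covers all time scales together, so the cost per scale is small when a stage is run at many scales at once.

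The main points of this paper are the following.
\begin{itemize}
\item \emph{A fixed order costs only a constant factor.} The error $O(b/\ell)$ is attainable with one-bit messages, and no message length gives a better order (Theorem \ref{thm:main}).
\item \emph{Hedging turns multiplicative losses into additive ones.} Adding a stage costs a small premium instead of a share of the tolerated density, and the premiums are summable (Propositions \ref{prop:hedge} and \ref{prop:recursion}).
\item \emph{One bit per player shrinks a list of candidates polynomially.} This gives one-bit leader election in $O(\log\log\ell)$ rounds (Theorem \ref{thm:rounds}), where the best bound known to us was $O(\log\ell)$.
\end{itemize}

Section \ref{sec:previous} discusses earlier work, and Section \ref{sec:example} explains the construction on a small example. Section \ref{sec:game} states the main theorem and proves its converse part. Section \ref{sec:hedge} gives the hedging strategy, and Section \ref{sec:lists} the operations on lists from which the protocol is built. Section \ref{sec:achieve} proves achievability. Section \ref{sec:rounds} treats protocols with several rounds.

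\smallskip
\begin{rem}
Our extractor is deterministic, but it uses samplers obtained by the probabilistic method. Unlike the extractors in \cite{cgrs}, it is not explicit. The constant in the upper bound is very large, and we do not determine the largest fraction of bad players that can be tolerated.
\end{rem}

\subsection*{Notations}
We write $\log$ for $\log_{2}$ and $[L]=\{1,\ldots,L\}$. The indicator of a statement $S$ is $\mathbf{1}\{S\}$. When $\ell$ is a power of two, the \emph{dyadic intervals} are those obtained from $[\ell]$ by repeated halving. The set of bad players is $B$, and the \emph{density} of an interval $I$ is $\rho(I):=|B\cap I|/|I|$. For $g$ a power of two, $\rho_{g}(I)$ is the largest density among the $g$ equal consecutive parts of $I$. All implied constants are absolute.

\section{Previous Works}\label{sec:previous}

\subsection{Games and Pricing Cones}

In \cite{li}, a channel is described by a downward closed cone of payoff functions, called portfolios. The encoder buys one portfolio per step and must limit its loss on every output sequence. A distribution $p$ corresponds to the halfspace $p^{\circ}=\{a:\langle p,a\rangle\le0\}$, and an unrestricted adversary to the cone of nonpositive payoffs. Martingales then translate between probabilistic and pathwise guarantees, as in \cite{ville,shafer}. We use this terminology, though none of the coding theorems in \cite{li}.

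The underlying fact that an arbitrary bounded sequence has nearly equal averages on neighboring intervals at most scales is well known. It is the basis of the prediction strategies of Drucker \cite{drucker} and of Qiao and Valiant \cite{qiao}. Their predictor chooses a scale at random. We have no trusted randomness, and must use all scales together.

\subsection{Collective Coin Flipping and Leader Election}

For one round of one-bit messages, Ajtai and Linial \cite{ajtai} tolerate $\Omega(\ell/\log^{2}\ell)$ bad players. With many rounds, Alon and Naor \cite{alonnaor} first obtained linear resilience. Russell and Zuckerman \cite{rz} and Feige \cite{feige} reduced the number of rounds to $\log^{*}\ell+O(1)$ using long messages, while $O(\log\ell)$ rounds are known to suffice for one-bit messages. In the latter case $\Omega(\log^{*}\ell)$ rounds are necessary \cite{rsz,cgrs2}.

We use Feige's lightest-bin rule \cite{feige}, and the selection of committees by samplers \cite{zuckerman,rz}. These two tools were combined by Gradwohl, Vadhan and Zuckerman \cite{gvz} for random selection when the honest players are a minority. We meet a similar situation, but with one-bit messages and with speakers who are never heard again.

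\subsection{Online Symbol-Fixing Sources}

Aggarwal et al.\ \cite{aorsv} showed that the error of an extractor cannot vanish when a constant fraction of the blocks is bad. Condensers were studied in \cite{cgr,cgrs}. The work closest to ours is \cite{cgrs}, which proves lower bounds through online influence, and obtains the two extractors mentioned above by running leader election in stages on separate groups of players. These are the best extractors known to us. As in \cite{cgrs}, we output the message of an elected leader. The new ingredients are the insured recursion over scales and the use of tuples of one-bit players as voters.

\section{Motivating Example: Two Stages}\label{sec:example}

Consider a procedure on an interval $I$. The left half of $I$ produces a list of candidates, and the right half shortens it. Suppose the procedure succeeds whenever both halves have density at most $\tau$. Its success indicator is then at least
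\begin{equation}
1-\rho_{2}(I)/\tau.\label{eq:example}
\end{equation}
Since $\rho_{2}(I)$ can be as large as $2\rho(I)$, nesting such procedures halves the tolerated density at each level.

Now run the procedure on every dyadic subinterval of $I$ at $S$ consecutive scales, using the same bits, and pool the resulting lists. The bound (\ref{eq:example}) is affine in $\rho_{2}$, so it can be averaged. We will see that the average of $\rho_{2}$ is at most $\rho(I)+1/(2\sqrt{S})$ for every $B$. The successful runs therefore have weight at least
\[
1-\frac{\rho(I)}{\tau}-\frac{1}{2\tau\sqrt{S}}.
\]
The factor $2$ has been replaced by an additive premium, and the pooled list is about $2^{S}$ times longer.

It remains to shorten the pooled list without lowering the weight of the successful runs, even when that weight is small. We will reduce lists of length $L$ to one of length about $L^{3/4}$, and this leaves room for $S$ proportional to $\log L$. As $\log L$ falls geometrically, the premiums $O(1/\sqrt{\log L})$ form a geometric series.

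\section{The Online Extraction Game}\label{sec:game}

\begin{defn}
Let $B\subseteq[\ell]$. A random sequence $X=(X_{1},\ldots,X_{\ell})$ with $X_{i}\in\{0,1\}^{n}$ is an \emph{online source with bad set $B$} if, for every $i\notin B$, the message $X_{i}$ is uniform conditional on $X_{1},\ldots,X_{i-1}$. The \emph{extraction game} with parameters $(\ell,n,m,b)$ is played as follows:
\begin{itemize}
\item The designer announces $f:(\{0,1\}^{n})^{\ell}\to\{0,1\}^{m}$.
\item The adversary chooses $B$ with $|B|\le b$, and an online source $X$ with bad set $B$.
\item The designer loses the total variation distance between $f(X)$ and the uniform distribution.
\end{itemize}
The smallest loss that the designer can guarantee is denoted by $\epsilon^{*}(\ell,n,m,b)$.
\end{defn}
\smallskip

For $n=1$ and fixed $B$, such a source is an instance of the games in \cite{li}, with the cone $(1/2,1/2)^{\circ}$ at good players and the nonpositive cone at bad players. The additional difficulty here is that the designer does not know which cone applies at which time.

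\smallskip
\begin{thm}[Optimal online extraction]\label{thm:main}
There is an absolute constant $C$ such that for all $1\le b\le\ell$ and $1\le m\le n$,
\[
\frac{b}{22\,\ell}\le\epsilon^{*}(\ell,n,m,b)\le C\,\frac{b}{\ell}.
\]
Moreover, there is a function of the first bits of the messages that elects a leader $\Lambda\in[\ell]$, such that the event $\{\Lambda=i\}$ depends only on the players before $i$, and $\mathbb{P}(\Lambda\in B)\le Cb/\ell$ for every online source with $|B|\le b$.
\end{thm}
\smallskip

The second statement implies the upper bound. Indeed, for every $T\subseteq\{0,1\}^{n}$ we have $\mathbb{P}(X_{\Lambda}\in T)\le\mathbb{P}(\Lambda\in B)+2^{-n}|T|$, so we can output the first $m$ bits of $X_{\Lambda}$. The leader is constructed in Section \ref{sec:achieve}. The lower bound is a standard martingale argument (compare \cite{aorsv,cgrs}), which we include for completeness.

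\begin{IEEEproof}[Lower bound in Theorem \ref{thm:main}]
Suppose $f$ guarantees a loss $\epsilon\le1/4$, and let $f_{1}$ be its first output bit. Under uniform messages, $\mathrm{Var}(f_{1})\ge1/4-\epsilon^{2}\ge3/16$. Divide the players into $\lceil\ell/b\rceil\le2\ell/b$ intervals of length at most $b$, and reveal one interval at a time. Some increment $D$ of the Doob martingale of $f_{1}$ has $\mathbb{E}[D^{2}]\ge3b/(32\ell)$.

Corrupt the corresponding interval. Given the past, draw its messages with density $1+D$ relative to the uniform distribution, which is possible since $|D|\le1$. This raises $\mathbb{E}[f_{1}]$ by $\mathbb{E}[D^{2}]$. Both expectations are within $\epsilon$ of $1/2$, so $\epsilon\ge3b/(64\ell)\ge b/(22\ell)$.
\end{IEEEproof}
\smallskip

For achievability we may take $n=1$, since the first bits of an online source form an online source. By ignoring fewer than half of the players, we may assume that $\ell$ is a power of two. Put
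\[
\theta:=b/\ell,\qquad\lambda:=\log\ell.
\]
By increasing $C$, we may assume that $\theta$ is below any fixed positive constant. As $\ell\ge1/\theta$, this also makes $\ell$ large. \emph{These assumptions are in force from now on.} Each step of the protocol reads an interval $J$, and relies only on the following property:
\begin{equation}
\text{given the bits before \ensuremath{J}, the good bits in \ensuremath{J} are independent and uniform.}\label{eq:fresh}
\end{equation}
None of the functions constructed below depends on $B$.

\section{Hedging Against the Locations of the Bad Players}\label{sec:hedge}

For a dyadic interval $I$, let $\mathcal{D}_{S}(I)$ consist of the $2^{S}-1$ intervals obtained from $I$ by $0,1,\ldots,S-1$ halvings. Give $J\in\mathcal{D}_{S}(I)$ the weight $p_{J}:=|J|/(S|I|)$. These weights sum to one.

\smallskip
\begin{prop}\label{prop:hedge}
Let $g=2^{h}$ and $|I|\ge2^{S-1}g$. For every $B$,
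\[
\sum_{J\in\mathcal{D}_{S}(I)}p_{J}\,\rho_{g}(J)\le\rho(I)+\sqrt{\frac{gh}{4S}}.
\]
\end{prop}

\begin{IEEEproof}
Consider the following deterministic game. Starting from $I_{0}=I$, an adversary repeatedly chooses a half $I_{s}$ of $I_{s-1}$. Write $r_{s}:=\rho(I_{s})$. Before move $s$, we buy the portfolio that pays
\[
a_{s}:=(1-2r_{s-1})(r_{s}-r_{s-1}).
\]
Its two possible payoffs sum to zero, so it belongs to $(1/2,1/2)^{\circ}$. Since
\[
r_{s}(1-r_{s})-r_{s-1}(1-r_{s-1})=a_{s}-(r_{s}-r_{s-1})^{2},
\]
every play satisfies
\begin{equation}
\sum_{s}(r_{s}-r_{s-1})^{2}\le\frac{1}{4}+\sum_{s}a_{s}.\label{eq:superhedge}
\end{equation}
Thus a capital of $1/4$ pays for the fluctuations at all scales. Let $V_{s}$ be the average of $(r_{s}-r_{s-1})^{2}$ over all plays. The portfolios cancel when (\ref{eq:superhedge}) is averaged, so $\sum_{s}V_{s}\le1/4$.

The quantity $(\rho_{g}(J)-\rho(J))^{2}$ is at most the sum of $(\rho(J')-\rho(J))^{2}$ over the $g$ parts $J'$ of $J$. The increments of $r_{s}$ are orthogonal, so the average of this sum over the intervals $J$ at depth $s$ is $g(V_{s+1}+\cdots+V_{s+h})$. Hence
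\[
\sum_{J}p_{J}(\rho_{g}(J)-\rho(J))^{2}\le\frac{gh}{4S}.
\]
The result follows from the Cauchy--Schwarz inequality and $\sum_{J}p_{J}\rho(J)=\rho(I)$.
\end{IEEEproof}

\section{The Calculus of Fair Lists}\label{sec:lists}

\subsection{Tickets and Tests}

The protocol passes a list of tickets from one stage to the next. A \emph{ticket} is an element of $U:=\{0,\ldots,\ell-1\}^{\lambda}$, and $\mu$ denotes the uniform distribution on $U$. Tickets are used to name later speakers. In a dyadic interval of length $M$, the $i$-th player \emph{named} by a ticket is the one whose offset is the $i$-th coordinate of the ticket modulo $M$. Under $\mu$, the named players are independent and uniform in the interval.

\smallskip
\begin{defn}
A \emph{test} for lists of length $L$ is a fixed sequence $\mathbf{A}=(A_{1},\ldots,A_{L})$ of subsets of $U$. For $u=(u_{1},\ldots,u_{L})\in U^{L}$, write
\[
\sigma(u,\mathbf{A}):=\frac{1}{L}\sum_{j}\mathbf{1}\{u_{j}\in A_{j}\},\qquad\mu(\mathbf{A}):=\frac{1}{L}\sum_{j}\mu(A_{j}).
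\]
A random list $u$ is \emph{$(q,\eta,\delta)$-fair} if every test satisfies
\[
\mathbb{P}\big(\sigma(u,\mathbf{A})<q\,\mu(\mathbf{A})-\eta\big)\le\delta.
\]
It is \emph{$q$-fair of width $w$} if it has length $4^{w}$ and is $(q,2^{-w/40},2^{-w^{2}})$-fair.
\end{defn}
\smallskip

A test may depend on $B$, but not on the bits. We allow any real $q\le1$. Fairness is preserved when $q$ is lowered, and holds trivially when $q\le0$. Fix the parameters
\[
\tau:=2^{-1025},\qquad W_{0}:=\lceil0.36\lambda\rceil,
\]
and let $g_{0}$ be the least power of two that is at least $\log\lambda+2$. Note that $4^{W_{0}}\le4\ell^{0.72}$.

\subsection{Creating, Shortening and Using a List}

The first operation creates a fair list, provided that none of its $g_{0}$ stages is crowded. It is proved in Appendix \ref{app:start}.

\smallskip
\begin{prop}[Creation]\label{prop:start}
Consider $g_{0}$ consecutive dyadic intervals of a common length $N$, where $\ell^{0.9}\le N\le\ell$. There is a function of their bits that is a $1$-fair list of width $W_{0}$ whenever each of the intervals has density at most $\tau$.
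\end{prop}
\smallskip

The second operation merges and shortens lists. Two features of it are essential: $q$ does not decrease, and $q$ may be very small. The proof is in Appendix \ref{app:reduce}.

\smallskip
\begin{prop}[Reduction]\label{prop:reduce}
Let $2^{10}\le w\le W_{0}$ and $K\le2^{w/100}$. Let $(p_{1},\ldots,p_{K})$ be a probability vector, and $J$ a dyadic interval with $|J|\ge\ell^{0.9}$. There is a map from $K$ lists of length $4^{w}$ and the bits of $J$ to a single list, with the following property. Suppose that:
\begin{itemize}
\item the lists are functions of the bits before $J$, and list $\kappa$ is $q_{\kappa}$-fair of width $w$;
\item $q:=\sum_{\kappa}p_{\kappa}q_{\kappa}\ge2^{-w/100}$ and $\rho(J)\le\tau$.
\end{itemize}
Then the output is $q$-fair of width $\lceil3w/4\rceil$.
\end{prop}
\smallskip

No independence between the input lists is required. The last operation elects a leader, and is proved in Appendix \ref{app:elect}. Its first part covers the case of so few bad players that no list is needed.

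\smallskip
\begin{prop}[Election]\label{prop:elect}
Let $Q$ be a dyadic interval with $\rho(Q)\le4\theta$.
\begin{enumerate}
\item If $\theta<\ell^{-1/200}$, then the bits of any dyadic interval of length at least $\ell/2$ determine a leader $\Lambda\in Q$ with $\mathbb{P}(\Lambda\in B)\le8\theta$.
\item Let $\theta\ge\ell^{-1/200}$ and $40\log(1/\theta)\le w\le\min\{60\log(1/\theta),W_{0}\}$. Let $J$ be dyadic with $|J|\ge\ell^{0.9}$ and $\rho(J)\le\theta^{0.9}$. Suppose the bits before $J$ determine a $q$-fair list of width $w$, where $1-q\le\theta^{0.9}$. Then this list and the bits of $J$ determine a leader $\Lambda\in Q$ with
\[
\mathbb{P}(\Lambda\in B)\le2(1-q)+12\theta.
\]
\end{enumerate}
\end{prop}

\section{The Insured Protocol}\label{sec:achieve}

We now combine the hedging strategy with the operations on lists. Define
\[
W_{r+1}:=\lceil3W_{r}/4\rceil,\qquad S_{r}:=\lfloor W_{r}/100\rfloor,\qquad g_{r}:=2\;\;\text{for }r\ge1.
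\]
The accumulated premium is given by $e_{0}:=0$ and
\begin{equation}
e_{r+1}:=e_{r}+2^{-W_{r}/100}+\frac{1}{\tau}\sqrt{\frac{g_{r}\log g_{r}}{4S_{r}}}.\label{eq:premium}
\end{equation}
We only use levels $r$ for which $W_{0},\ldots,W_{r-1}\ge2^{10}$. In this range, $W_{i+1}\le0.8W_{i}$ for $i<r$.

\smallskip
\begin{prop}\label{prop:recursion}
For every such $r$ and every dyadic interval $I$ with $|I|\ge\ell^{0.95}2^{S_{0}+\cdots+S_{r-1}}$, there is a function $\Pi_{r}(I)$ of the bits of $I$ that is, for every online source, a $q_{r}(I)$-fair list of width $W_{r}$, where
\[
q_{r}(I):=1-\frac{\rho_{g_{r}}(I)}{\tau}-e_{r}.
\]
\end{prop}

\begin{IEEEproof}
For $r=0$, apply Proposition \ref{prop:start} to the $g_{0}$ parts of $I$. If $\rho_{g_{0}}(I)\le\tau$, the list is $1$-fair. Otherwise $q_{0}(I)<0$, and there is nothing to prove.

To construct $\Pi_{r+1}(I)$, let $I'$ and $I''$ be the left and right halves of $I$. Compute $\Pi_{r}(J)$ for every $J\in\mathcal{D}_{S_{r}}(I')$. These intervals have length at least $2^{-S_{r}}|I|$, so the induction hypothesis applies to them. There are fewer than $2^{W_{r}/100}$ of them. Merge their lists by Proposition \ref{prop:reduce}, with the weights $p_{J}$ and the bits of $I''$.

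By Proposition \ref{prop:hedge}, the inequality $\rho(I')\le\rho_{2}(I)$, and (\ref{eq:premium}),
\begin{align*}
q:=\sum_{J}p_{J}\,q_{r}(J) & \ge1-\frac{\rho(I')}{\tau}-\frac{1}{\tau}\sqrt{\frac{g_{r}\log g_{r}}{4S_{r}}}-e_{r}\\
 & \ge q_{r+1}(I)+2^{-W_{r}/100}.
\end{align*}
If $q_{r+1}(I)\le0$, the claim is trivial. If $q_{r+1}(I)>0$, then $\rho(I'')\le\rho_{2}(I)<\tau$ and $q\ge2^{-W_{r}/100}$. Proposition \ref{prop:reduce} then shows that the output is $q$-fair of width $W_{r+1}$, and hence also $q_{r+1}(I)$-fair.
\end{IEEEproof}
\smallskip

\begin{IEEEproof}[Achievability of Theorem \ref{thm:main}]
Let $Q$ be the last quarter of the players, so that $\rho(Q)\le4\theta$. We will elect $\Lambda\in Q$ using only the first three quarters. If $\theta<\ell^{-1/200}$, apply the first part of Proposition \ref{prop:elect} to the first half. Assume from now on that $\theta\ge\ell^{-1/200}$.

We claim that the first half $I$ yields a $q$-fair list of width $w$, where
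\begin{equation}
1-q=O(\theta),\qquad40\log(1/\theta)\le w\le\min\{W_{0},\theta^{-3}\}.\label{eq:firsthalf}
\end{equation}

Suppose first that $\theta<\lambda^{-1/3}$. Each of the $g_{0}$ parts of $I$ has density at most $2g_{0}\theta\le\tau$, since $g_{0}=O(\log\lambda)$. Proposition \ref{prop:start} gives $q=1$ and $w=W_{0}$. Here $W_{0}\le\lambda<\theta^{-3}$ and $W_{0}\ge72\log(1/\theta)$, so (\ref{eq:firsthalf}) holds.

Suppose next that $\theta\ge\lambda^{-1/3}$. Let $r$ be the least index with $W_{r}\le\theta^{-2}$. Then $r\ge1$, because $\theta^{-2}\le\lambda^{2/3}<W_{0}$. Also $W_{r-1}>\theta^{-2}\ge2^{10}$ and $W_{r}\ge\frac{3}{4}\theta^{-2}\ge40\log(1/\theta)$. Since $\sum_{i<r}S_{i}\le W_{0}/20\le0.02\lambda$, the interval $I$ is long enough for Proposition \ref{prop:recursion}.

The first increment in (\ref{eq:premium}) is $O(\lambda^{-1/3})$, and the increment with index $i\ge1$ is $O(W_{i}^{-1/2})$. Summing the geometric series gives
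\[
e_{r}=O\big(\lambda^{-1/3}+W_{r-1}^{-1/2}\big)=O(\theta).
\]
As $\rho_{2}(I)\le4\theta$, the list $\Pi_{r}(I)$ satisfies (\ref{eq:firsthalf}). This proves the claim.

Now divide the third quarter into $k$ equal parts, where $k$ is the least power of two exceeding $10\log(1/\theta)+1$. Each part has length at least $\ell^{0.9}$, and density at most $4k\theta\le\min\{\tau,\theta^{0.9}\}$. As long as $w>60\log(1/\theta)$, apply Proposition \ref{prop:reduce} with $K=1$ to the next unused part. Its hypotheses hold because $w\ge2^{10}$ and $q\ge1/2$.

Each application preserves $q$ and multiplies $w$ by a factor between $0.75$ and $0.8$. Since initially $w\le\theta^{-3}$, the process stops within $k-1$ steps, with $40\log(1/\theta)\le w\le60\log(1/\theta)$. Applying the second part of Proposition \ref{prop:elect} to the last part gives
\[
\mathbb{P}(\Lambda\in B)\le2(1-q)+12\theta=O(\theta).
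\]
\end{IEEEproof}

\section{Leader Election with One Bit per Round}\label{sec:rounds}

In the usual full-information model \cite{benor,rz}, all $\ell$ players speak in every round, and the bad players hear the good messages of the current round before choosing theirs. The set of bad players is fixed in advance. Every round then has the same density, so insurance is unnecessary and the operations of Section \ref{sec:lists} suffice.

\smallskip
\begin{thm}\label{thm:rounds}
For all $1\le b\le\ell$, there is a leader election protocol in the full-information model with $O(\log\log\ell)$ rounds, in which each player sends one bit per round, and the leader is bad with probability $O(b/\ell)$ whenever at most $b$ players are bad.
\end{thm}

\begin{IEEEproof}
Make the same assumptions on $\ell$ and $\theta$ as in Section \ref{sec:game}. Regard each round as a new interval of length $\ell$. It has density at most $\theta$ and satisfies (\ref{eq:fresh}). The proofs of Propositions \ref{prop:start}, \ref{prop:reduce} and \ref{prop:elect} use no other property of the source, so they apply to these intervals, with $Q$ the set of all players.

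If $\theta<\ell^{-1/200}$, one round suffices by Proposition \ref{prop:elect}. Otherwise, create a $1$-fair list of width $W_{0}$ in $g_{0}=O(\log\lambda)$ rounds. Use $O(\log\lambda)$ reductions with $K=1$ to bring its width between $40\log(1/\theta)$ and $60\log(1/\theta)$. Then elect the leader in one more round.
\end{IEEEproof}
\smallskip

\begin{rem}
The protocols in \cite{rz,feige} tolerate any fixed fraction of bad players below $1/2$, whereas Theorem \ref{thm:rounds} is useful only below a small constant fraction. The gap between $\Omega(\log^{*}\ell)$ and $O(\log\log\ell)$ rounds remains open.
\end{rem}

\appendix

\subsection{Sampling and Voting}\label{app:tools}

We first record the standard existence result for averaging samplers (see \cite{zuckerman}), in the form that we need.

\smallskip
\begin{prop}\label{prop:sampler}
Let $\mathcal{Z},\mathcal{V}$ be finite sets, $\pi$ a distribution on $\mathcal{V}$, and $L\ge(\log|\mathcal{Z}|+1)/\eta^{2}$. There is a map $G:\mathcal{Z}\to\mathcal{V}^{L}$ such that for all $T_{1},\ldots,T_{L}\subseteq\mathcal{V}$, fewer than $L|\mathcal{V}|$ points $z$ satisfy
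\begin{equation}
\frac{1}{L}\sum_{j}\mathbf{1}\{G_{j}(z)\in T_{j}\}<\frac{1}{L}\sum_{j}\pi(T_{j})-\eta.\label{eq:exceptional}
\end{equation}
\end{prop}

\begin{IEEEproof}
Draw all $G_{j}(z)$ independently from $\pi$, and put $H:=L|\mathcal{V}|$. Fix the sets $T_{j}$ and $H$ distinct points. By Hoeffding's inequality, all these points satisfy (\ref{eq:exceptional}) with probability at most $e^{-2\eta^{2}LH}$. There are $2^{H}$ choices of the sets and at most $|\mathcal{Z}|^{H}$ choices of the points. The union bound gives $(2|\mathcal{Z}|e^{-2\eta^{2}L})^{H}<1$.
\end{IEEEproof}
\smallskip

We call the points satisfying (\ref{eq:exceptional}) \emph{exceptional}. The next proposition supplies a point that is unlikely to be exceptional.

Suppose we have $K$ lists of length $L$, where $L$ is a power of two, and a dyadic interval $J$ with $|J|\ge L$. Divide $J$ into $L$ equal \emph{windows}. Each pair $(\kappa,j)\in[K]\times[L]$ is a \emph{voter}. Its vote, an element of $\{0,1\}^{w}$, consists of the bits of the first $w$ players in window $j$ named by the $j$-th ticket of list $\kappa$. Find the least popular value in $\{0,1\}^{w}$, breaking ties in a fixed way, and let $Z$ be the set of voters who chose it.

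Then $Z$ belongs to the family $\mathcal{Z}$ of sets of at most $KL2^{-w}$ voters. The inequality $\sum_{i\le k}\binom{N}{i}\le(eN/k)^{k}$ gives
\begin{equation}
\log|\mathcal{Z}|\le(w+2)KL2^{-w}.\label{eq:length}
\end{equation}

\begin{prop}\label{prop:vote}
Let $2^{10}\le w\le\lambda$, $K\le2^{w/2}$, $|J|\ge512wL$ and $\rho(J)\le\tau$. Suppose the lists are functions of the bits before $J$, and one of them is $(2^{-w/100},2^{-w/40},\delta)$-fair. If $\mathcal{F}\subseteq\mathcal{Z}$ is determined by the bits before $J$ and $|\mathcal{F}|\le H$, then
\[
\mathbb{P}(Z\in\mathcal{F})\le\delta+H\,2^{w}\exp(-L2^{-1.1w}).
\]
\end{prop}

\begin{IEEEproof}
Let $A_{j}$ be the set of tickets whose first $w$ named players in window $j$ are distinct and good. If this window has density $\rho_{j}$, then
\[
\mu(A_{j})\ge\max\{1-\rho_{j}-1/512,\,0\}^{w},
\]
because it has at least $512w$ players. By convexity, $\mu(\mathbf{A})\ge(1-\tau-1/512)^{w}\ge2^{-w/100}$. Except with probability $\delta$, the fair list therefore has at least
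\[
L(2^{-w/50}-2^{-w/40})\ge L2^{-w/50-1}=:\Gamma
\]
positions $j$ whose ticket lies in $A_{j}$. Call the corresponding voters honest.

Condition on bits before $J$ for which this holds. The honest voters lie in different windows, so their votes are independent and uniform by (\ref{eq:fresh}). Fix $z\in\mathcal{F}$ and $y\in\{0,1\}^{w}$. If $y$ is selected and $Z=z$, then no honest voter outside $z$ votes for $y$. Since $|z|\le L2^{-w/2}\le\Gamma/2$, this has probability at most
\[
(1-2^{-w})^{\Gamma/2}\le\exp(-L2^{-1.02w-2})\le\exp(-L2^{-1.1w}).
\]
Sum over $z$ and $y$.
\end{IEEEproof}

\subsection{Proof of Proposition \ref{prop:start}}\label{app:start}

Let $w_{t}:=2^{10+t}$ and $L_{t}:=N2^{-w_{t}/4}$ for $t=0,\ldots,t_{*}$, where $t_{*}$ is the last index with $w_{t}\le\frac{1}{2}\log N$. Then $w_{t_{*}}>\frac{1}{4}\log N$ and $t_{*}+2\le g_{0}$. Also put $w_{t_{*}+1}:=W_{0}$ and $L_{t_{*}+1}:=4^{W_{0}}$. Number the given intervals from $0$.

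For $t=0,\ldots,t_{*}+1$, we use intervals $0,\ldots,t$ to construct a list of length $L_{t}$ that is $(1,2^{-w_{t}/40},\delta_{t})$-fair, where
\[
\delta_{t}:=(t+1)\,2^{\lambda^{2}+2\lambda}\exp(-\ell^{0.29}).
\]
This proves the proposition, since $\delta_{t_{*}+1}\le2^{-W_{0}^{2}}$. Each list has the form $G(Z)$, where $G$ comes from Proposition \ref{prop:sampler} with $\mathcal{V}=U$, $\pi=\mu$, $L=L_{t}$ and $\eta=2^{-w_{t}/40}$. Every test then has fewer than $H:=\ell|U|=2^{\lambda^{2}+\lambda}$ exceptional points.

For $t=0$, let $Z$ consist of the first $N2^{-1024}$ bits of interval $0$. The sampler exists because $L_{0}\ge(N2^{-1024}+1)2^{w_{0}/20}$. At most $\tau N$ of these bits are bad, which is half of them. Hence $Z$ is exceptional with probability at most $H2^{-\tau N}\le\delta_{0}$.

Given list $t\le t_{*}$, obtain $Z$ by voting in interval $t+1$ with $K=1$ and $w=w_{t}$. The condition $N\ge512w_{t}L_{t}$ holds since $w_{t}\ge2^{10}$. By (\ref{eq:length}) and $N2^{-5w_{t}/4}\ge1$,
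\[
\log|\mathcal{Z}|+1\le(w_{t}+3)N2^{-5w_{t}/4}.
\]
The sampler for list $t+1$ exists if this is at most $L_{t+1}2^{-w_{t+1}/20}$. For $t<t_{*}$, the latter quantity equals $N2^{-0.6w_{t}}$, which suffices. For $t=t_{*}$, it equals $2^{1.95W_{0}}\ge\ell^{0.702}$, whereas $\log|\mathcal{Z}|+1\le\lambda\,\ell^{11/16}$.

Finally, $L_{t}2^{-1.1w_{t}}=N2^{-1.35w_{t}}\ge N^{0.325}\ge\ell^{0.29}$. By Proposition \ref{prop:vote}, the point $Z$ is exceptional for any given test with probability at most
\[
\delta_{t}+H2^{w_{t}}\exp(-\ell^{0.29})\le\delta_{t+1}.
\]

\subsection{Proof of Proposition \ref{prop:reduce}}\label{app:reduce}

Write $L:=4^{w}$, $w':=\lceil3w/4\rceil$, $L':=4^{w'}$, $\eta:=2^{-w/40}$ and $\delta:=2^{-w^{2}}$. Denote the $i$-th ticket of list $\kappa$ by $u_{\kappa,i}$. Obtain $Z$ by voting in $J$ with all $K$ lists. By (\ref{eq:length}),
\[
(\log|\mathcal{Z}|+1)/\eta^{2}\le(w+3)2^{1.06w}\le2^{1.5w}\le L'.
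\]
Proposition \ref{prop:sampler} therefore gives a map $G:\mathcal{Z}\to\mathcal{V}^{L'}$ with accuracy $\eta$, for $\mathcal{V}:=[K]\times[L]$ and $\pi(\kappa,i):=p_{\kappa}/L$. The output is the list $u'$ whose $j$-th ticket is $u_{G_{j}(Z)}$.

Fix a test $\mathbf{A}=(A_{1},\ldots,A_{L'})$, and let $T_{j}:=\{(\kappa,i):u_{\kappa,i}\in A_{j}\}$. For each $\kappa$ and $j$, apply the fairness of list $\kappa$ to the constant test $(A_{j},\ldots,A_{j})$. Averaging with the weights $p_{\kappa}$ shows that, except with probability $KL'\delta$,
\begin{equation}
\pi(T_{j})\ge q\,\mu(A_{j})-\eta\qquad\text{for all }j.\label{eq:pooled}
\end{equation}

The exceptional points for $T_{1},\ldots,T_{L'}$ are determined by the bits before $J$, and there are fewer than $L'KL\le2^{4w}$ of them. Since $q\ge2^{-w/100}$, some list has $q_{\kappa}\ge2^{-w/100}$. Also $|J|\ge\ell^{0.9}\ge512wL$. By Proposition \ref{prop:vote}, the point $Z$ is exceptional with probability at most $\delta+2^{5w}\exp(-2^{0.9w})$.

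If (\ref{eq:pooled}) holds and $Z$ is not exceptional, then
\[
\sigma(u',\mathbf{A})\ge q\,\mu(\mathbf{A})-2\eta\ge q\,\mu(\mathbf{A})-2^{-w'/40},
\]
where we used $w-w'\ge40$. Since $w'\le0.8w$, the total probability of failure is at most
\[
(KL'+1)2^{-w^{2}}+2^{5w}\exp(-2^{0.9w})\le2^{-w^{2}+2w}\le2^{-(w')^{2}}.
\]

\subsection{Proof of Proposition \ref{prop:elect}}\label{app:elect}

We use the following theorem of Chattopadhyay and Zuckerman \cite{cz} on resilient functions, with their exponent parameter set to $0.002$. There is a constant $c>0$ such that for all large $N$, some $F:\{0,1\}^{N}\to\{0,1\}$ has these two properties:
\begin{itemize}
\item On a uniform input, $|\mathbb{P}(F=1)-1/2|\le N^{-c}$.
\item For every $T\subseteq[N]$, uniform values of the coordinates outside $T$ leave $F$ undetermined with probability at most $|T|N^{-0.998}$.
\end{itemize}

Apply $F$ to $t$ strings of length $N$, obtaining $Y\in\{0,1\}^{t}$. Suppose that, apart from a fixed set of at most $s$ coordinates in each string, all bits are independent and uniform. The excluded bits may depend on everything else. Then
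\begin{equation}
\mathbb{P}(Y=y)\le\Big(\frac{1}{2}+N^{-c}+sN^{-0.998}\Big)^{t}\qquad\text{for every }y.\label{eq:select}
\end{equation}
Indeed, $Y=y$ requires that for each $i$, some values of the excluded bits in string $i$ give the output $y_{i}$. These $t$ events are independent, and each has probability at most the base in (\ref{eq:select}).

For the first part, use $t=\log|Q|\le\lambda$ disjoint groups of $N=\lfloor\ell/(2\lambda)\rfloor$ players, and take $s=b$. Then $sN^{-0.998}\le4\lambda\theta\ell^{0.002}\le4\lambda\ell^{-0.003}$, so the right side of (\ref{eq:select}) is at most $2/|Q|$. Interpret $Y$ as a member $\Lambda$ of $Q$. This gives $\mathbb{P}(\Lambda\in B)\le2\rho(Q)\le8\theta$.

For the second part, let $u$ be the list. Its length $N:=4^{w}$ lies between $\theta^{-80}$ and $\theta^{-120}$, and both $2^{-w/40}$ and $2^{-w^{2}}$ are at most $\theta$. Divide $J$ into $N$ windows, each of length at least $\ell^{0.18}/4$. Let $t:=2w$, which is at most $\lambda$. The $j$-th coordinate of string $i\in[t]$ is the bit of the $i$-th player named by $u_{j}$ in window $j$. Interpret $Y$ as an index in $[N]$, and let $\Lambda$ be the first player in $Q$ named by $u_{Y}$.

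We apply two tests to $u$. For the first, let $A_{j}$ be the set of tickets whose first $t$ named players in window $j$ are distinct and good. A union bound gives
\[
1-\mu(\mathbf{A})\le t\rho(J)+4t^{2}\ell^{-0.18}\le t\theta^{0.9}+\theta.
\]
Hence, except with probability $\theta$, the fraction of indices with $u_{j}\notin A_{j}$ is at most $(1-q)+t\theta^{0.9}+2\theta\le\theta^{2/3}$.

For the second test, take at every index the set of tickets whose first named player in $Q$ is good. This set has measure at least $1-4\theta$. Hence, except with probability $\theta$, at most a fraction $(1-q)+5\theta$ of the tickets in $u$ would elect a bad leader.

Condition on bits before $J$ for which both conclusions hold. By (\ref{eq:fresh}), we may use (\ref{eq:select}) with $s=\theta^{2/3}N$. Here $sN^{-0.998}\le\theta^{2/3-0.24}$, $N^{-c}\le\theta^{80c}$ and $t\le120\log(1/\theta)$. Each index is therefore chosen with probability at most $2/N$, and
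\[
\mathbb{P}(\Lambda\in B)\le2\theta+2\big((1-q)+5\theta\big)=2(1-q)+12\theta.
\]

\end{document}
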